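\documentclass[11pt,a4paper,leqno]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Manifolds with ample canonical bundle\\
whose holomorphic Euler characteristic has the wrong sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{constr}[defn]{Construction}
\newtheorem{exmp}[defn]{Example}

\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}[defn]

\newtheoremstyle{citing}
{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{varthm}{}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mH}{{\mathbb H}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mZ}{{\mathbb Z}}
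\newcommand{\wdiv}{\mathrm{div}}
\newcommand{\tr}{\mathrm{tr}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
A smooth projective variety of dimension at most $3$ with ample canonical
bundle satisfies $\chi(\omega_X)>0$. We show that this fails in every
dimension $n\ge4$. We also show that for $n\ge 4$ the numbers
$\chi(\Omega_X^p)$ of smooth minimal $n$-folds of general type satisfy
no non-trivial homogeneous linear inequality.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
The geography problem asks which Chern numbers occur on smooth
minimal varieties of general type (see \cite{Hu89}).
In low dimensions its most basic restriction is
\begin{align}
\chi(\omega_X)=(-1)^{n}\chi(\sO_X)>0,\qquad n=\dim X. \label{sign}
\end{align}
For curves this says that the genus is at least $2$, and for surfaces it is
classical. For threefolds one has $24\chi(\omega_X)=K_X\cdot c_2(X)$, so
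(\ref{sign}) follows from the inequality of S.-T.\@ Yau when $K_X$ is ample
(\cite{Y77}), and from that of Y.\@ Miyaoka when $K_X$ is nef and big
(\cite{Mi87}). From dimension $4$ on, the Todd genus involves Chern numbers
which do not appear in these inequalities. R.\@ Du and H.\@ Sun bounded
$|\chi(\sO_X)|$ by a multiple of $K_X^n$ when $K_X$ is ample (\cite{DS22}).
To our knowledge, the question whether (\ref{sign}) persists has remained
unanswered.

Earlier work changes the hypothesis in one of two directions.
One may add a topological assumption.
M.\@ Gromov proved (\ref{sign}) for K\"ahler hyperbolic manifolds
(\cite{Gr91}). M.\@ Green and R.\@ Lazarsfeld proved $\chi(\omega_X)\ge0$ for
varieties of maximal Albanese dimension (\cite{GL87}), and J.\@ Koll\'ar
predicted the same when the fundamental group is generically large
(\cite{Ko95}). Or one may allow the minimal model to be singular.
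Then (\ref{sign}) fails already for threefolds (see for instance
\cite{EL97}), because non-Gorenstein points contribute correction terms to
the Riemann-Roch formula (\cite{R87}).

We answer the question in the negative, even when $K_X$ is both ample and
globally generated.

\begin{varthm}[Theorem \ref{thmA}]
For every $n\ge4$ there exists a smooth projective $n$-fold $X$ such that
$K_X$ is ample and globally generated and $\chi(\omega_X)<0$.
For $n=4$ we can take $X$ simply connected with $\chi(\omega_X)=-35$.
For each $n\ge5$ the values of $\chi(\omega_X)$ are not bounded from below.
\end{varthm}

One might hope to repair (\ref{sign}) by using the other numbers
$\chi(\Omega_X^p)$. Their linear combinations are the Chern numbers
determined by Hodge numbers (see \cite{KS13}). They include the signature and
the topological Euler number, and for surfaces they include all Chern numbers.
For smooth minimal varieties no such repair is possible.

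\begin{varthm}[Theorem \ref{thmB}]
Let $n\ge4$, and let $\lambda(X)=\sum_{0\le p\le n/2}a_p\chi(\Omega_X^p)$
with real coefficients $a_p$, not all zero.
Then $\lambda$ takes both positive and negative values on minimal manifolds
of general type of dimension $n$.
If $n\ge5$, or if $\lambda(X)=\chi(\sO_X)$, these values are bounded neither
from above nor from below.
\end{varthm}

Our examples are resolutions of quotients of products of curves.
Such varieties have been used to prescribe Hodge numbers by S.\@ Schreieder
(\cite{Sc15}), and their pluricanonical systems and their rigidity are studied
in \cite{FGP20} and \cite{FG23}.
Our task is to choose the singularities so that their Riemann-Roch
contributions are negative and outweigh the main term, while the resolution
still has ample, or nef, canonical bundle.
We compute the contributions by the holomorphic Lefschetz formula in
Subsection \ref{prelim}. The fourth power of the Fermat quintic curve then
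gives Theorem \ref{thmA} (Subsection \ref{proofA}).
Theorem \ref{thmB} comes from a linear relation with positive coefficients
among the invariants of four fourfolds (Subsection \ref{proofB}).

\section{Statement of the theorems}
All varieties are complex and irreducible, and $\mu_r$ is the group of
$r$-th roots of unity.

\begin{defn}
A {\itshape minimal manifold of general type} is a smooth projective variety
whose canonical divisor is nef and big.
The {\itshape $\chi_y$-genus} of a smooth projective $n$-fold $X$ is
\begin{align*}
\chi_y(X)=\sum_{p=0}^n\chi(\Omega_X^p)\,y^p
=\sum_{p,q}(-1)^qh^{p,q}(X)\,y^p.
\end{align*}
\end{defn}

The values of $\chi_y(X)$ at $y=0,1,-1$ are $\chi(\sO_X)$, the signature
$\sigma(X)$ and the topological Euler number $e(X)$.
The $\chi_y$-genus is multiplicative in products, and an \'etale cover of
degree $d$ multiplies it by $d$. Serre duality gives
$\chi(\Omega_X^p)=(-1)^n\chi(\Omega_X^{n-p})$, which is why only
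$p\le n/2$ occurs below.

\begin{thm}\label{thmA}
For every $n\ge4$ there exists a smooth projective $n$-fold $X$ such that
$K_X$ is ample and globally generated and $\chi(\omega_X)<0$.
For $n=4$ we can take $X$ simply connected with $\chi(\omega_X)=-35$.
For each $n\ge5$ the values of $\chi(\omega_X)$ are not bounded from below.
\end{thm}

\begin{rem}
The canonical strip hypothesis of V.\@ Golyshev (\cite{Go09}) asks that all
zeros of the polynomial $\chi(\sO_X(tK_X))$ satisfy $0<\mathrm{Re}\,t<1$.
Counterexamples of large dimension were obtained from moduli spaces of
bundles in \cite{BGM22}. For the varieties of Theorem \ref{thmA} this
polynomial is negative at $t=1$, so it has a real zero $t>1$.
Thus the hypothesis fails for a fourfold with ample canonical bundle.
\end{rem}

\begin{thm}\label{thmB}
Let $n\ge4$, and let $\lambda(X)=\sum_{0\le p\le n/2}a_p\chi(\Omega_X^p)$
with real coefficients $a_p$, not all zero.
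Then $\lambda$ takes both positive and negative values on minimal manifolds
of general type of dimension $n$.
If $n\ge5$, or if $\lambda(X)=\chi(\sO_X)$, these values are bounded neither
from above nor from below.
\end{thm}

\begin{rem}
The bound $n\ge4$ is optimal in both theorems, since (\ref{sign}) holds
for $n\le3$. We do not know whether $\chi(\sO_X)$ is bounded from below on
fourfolds with ample $K_X$, nor whether Theorem \ref{thmB} holds with $K_X$
ample.
\end{rem}

\section{Proof of the theorems}
\subsection{Strategy and construction}
All our examples are built from one construction.

\begin{constr}\label{constr}
Let $n\ge3$ and $r\ge2$. Let a finite group $G$ act faithfully on smooth
projective curves $C_1,\dots,C_n$ of genera $g_i\ge2$, and diagonally on
$V=C_1\times\dots\times C_n$.
The set $Z\subset V$ of points with non-trivial stabilizer is finite.
We assume the following.
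\begin{enumerate}
\item[$(*)$] For every $P\in Z$, the stabilizer $G_P$ is cyclic of order $r$
and acts on the tangent space $T_PV$ by scalars.
\end{enumerate}
Let $b\colon\tilde V\to V$ be the blow-up of $Z$, with exceptional divisor
$E=\sum_{P\in Z}E_P$, and let
\begin{align*}
\pi\colon\tilde V\to X=\tilde V/G
\end{align*}
be the quotient. We write $N=r|Z|/|G|$ for the number of $G$-orbits in $Z$.
\end{constr}

\begin{lem}\label{smooth}
The variety $X$ is smooth and projective, and
\begin{align}
\pi^*K_X=b^*K_V-(r-n)E. \label{can}
\end{align}
\end{lem}

\begin{proof}
The group $G$ acts freely on $\tilde V\setminus E$.
At $P\in Z$ we take local coordinates $z_1,\dots,z_n$ in which $G_P$ acts
linearly. It then acts as the group of scalars $\mu_r$.
On the chart $(z_1,z_2/z_1,\dots,z_n/z_1)$ of $\tilde V$ it acts on the first
coordinate only, and the other charts are alike.
So $X$ is smooth and $K_{\tilde V}=\pi^*K_X+(r-1)E$.
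Comparison with $K_{\tilde V}=b^*K_V+(n-1)E$ gives (\ref{can}).
\end{proof}

Thus $X$ is a resolution of $V/G$, which has $N$ singular points of type
$\frac1r(1,\dots,1)$. The divisor $K_X$ is relatively trivial if $r=n$ and
relatively ample if $r>n$. We apply this to two series.

\begin{exmp}\label{fermat}
For $r\ge4$, let every $C_i$ be the Fermat curve
\begin{align*}
C=\{x_0^r+x_1^r+x_2^r=0\}\subset\mP^2,
\end{align*}
so that $g_i-1=r(r-3)/2$. Let $G=\mu_r^3/\mu_r$ act by multiplying the
coordinates.

At most one coordinate vanishes at any point of $C$. If none vanishes, the
stabilizer is trivial. At each of the $r$ points with $x_j=0$, the stabilizer
is the image of the $j$-th factor $\mu_r$. It acts by multiplication on the
local parameter $x_j/x_k$, where $k\neq j$.
Any two of these three subgroups meet trivially.

Denote by $x_{i0},x_{i1},x_{i2}$ the coordinates on $C_i$.
It follows that $(*)$ holds and that
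\begin{align*}
Z=Z_0\sqcup Z_1\sqcup Z_2,\qquad Z_j=\{x_{1j}=\dots=x_{nj}=0\}.
\end{align*}
Hence $|Z|=3r^n$ and $N=3r^{n-1}$. We call the resulting variety $X_{n,r}$.
\end{exmp}

\begin{exmp}\label{cyclic}
For $m\ge1$, let $D_m$ be the smooth projective model of $w^4=t^{4m}-1$,
with $G=\mu_4$ acting by multiplication on $w$.
There are $4m$ fixed points, at which $w$ is a local parameter, and the action
is free elsewhere. So $D_m$ has genus $6m-3$.
The product $V=D_1^3\times D_m$ satisfies $(*)$ with $n=r=4$ and $N=256m$.
We call the resulting fourfold $Y_m$.
\end{exmp}

We shall prove Theorem \ref{thmA} with $X_{4,5}$.
For Theorem \ref{thmB} we also need $X_{4,4}$, $X_{3,4}$ and the $Y_m$.

\subsection{Preliminaries}\label{prelim}
We begin with the positivity of the canonical divisor.

\begin{prop}\label{positive}
The canonical divisor of $X_{n,r}$ is ample if $4\le n<r$.
The varieties $X_{4,4}$, $X_{3,4}$ and $Y_m$ are minimal manifolds of general
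type.
\end{prop}

\begin{proof}
Since $\pi$ is finite and surjective, it suffices to treat $\pi^*K_X$.
For $X_{4,4}$ and $Y_m$ it equals $b^*K_V$ by (\ref{can}), and so it is nef
and big.

In Example \ref{fermat} put $H=\sO_V(1,\dots,1)$ and $M=b^*H-E$.
We claim that $\sI_Z\otimes H$, and hence $M$, is globally generated.
For distinct indices $i_0,i_1,i_2$, multiply
$x_{i_00}\,x_{i_11}\,x_{i_22}$ by an arbitrary linear form on each of the other
$n-3$ factors. This gives a section of $\sI_Z\otimes H$.

Let $P\notin Z$, and put $S_j=\{i\mid x_{ij}(P)\neq0\}$.
Each $S_j$ is non-empty, and the union of any two of them is $\{1,\dots,n\}$.
As $n\ge3$, Hall's marriage theorem gives distinct $i_j\in S_j$.
So one of our sections does not vanish at $P$.
Now let $P\in Z$, say $P\in Z_0$. No $x_{i1}$ or $x_{i2}$ vanishes at $P$,
so for every $i$ one of our sections is $x_{i0}$ times a unit near $P$.
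These generate the maximal ideal of $P$, and the claim follows.

Since $K_V=(r-3)H$, formula (\ref{can}) becomes
\begin{align*}
\pi^*K_X=(n-3)\,b^*H+(r-n)M.
\end{align*}
Suppose that $4\le n<r$. Then this divisor is globally generated.
It has positive degree on every curve, because $b^*H$ is positive on the
curves not contracted by $b$, and $M$ is positive on the contracted ones.
Therefore it is ample.
For $(n,r)=(3,4)$ it equals $M$, which is nef with
$M^3=H^3-|Z|=6\cdot4^3-3\cdot4^3>0$.
\end{proof}

Next we recall the holomorphic Lefschetz formula for a curve (\cite{AB68}).

\begin{thm}\label{lefschetz}
Let $\gamma\neq1$ be an automorphism of finite order of a smooth projective
curve $C$. For a fixed point $P$, let $\zeta_P$ be the eigenvalue of
$\gamma^*$ on the cotangent space at $P$. Then
\begin{align*}
\sum_{p,q}(-1)^qy^p\,\tr\bigl(\gamma^*\mid H^q(C,\Omega_C^p)\bigr)
=\sum_{\gamma(P)=P}\frac{1+y\zeta_P}{1-\zeta_P}.
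\end{align*}
\end{thm}

This gives a Riemann-Roch formula with one local contribution for each
singular point of $V/G$, of the kind developed in \cite{R87}.

\begin{prop}\label{RR}
In Construction \ref{constr} we have
\begin{align}
\chi_y(X)=\frac{\prod_i(1-g_i)}{|G|}\,(1-y)^n+N\,c_{n,r}(y), \label{eqRR}
\end{align}
where
\begin{align*}
c_{n,r}(y)=\frac1r\sum_{\zeta\in\mu_r\setminus\{1\}}
\Bigl(\frac{1+y\zeta}{1-\zeta}\Bigr)^n+\sum_{p=1}^{n-1}(-y)^p.
\end{align*}
\end{prop}

\begin{proof}
The map $\pi^*$ identifies $H^*(X,\mC)$ with $H^*(\tilde V,\mC)^G$ and
respects the Hodge decompositions.
The cohomology of $\tilde V$ is the direct sum of that of $V$ and the space
with basis $[E_P]^p$, where $P\in Z$ and $0<p<n$.
The class $[E_P]^p$ has type $(p,p)$, and $G$ permutes these classes. Hence
\begin{align}
h^{p,q}(X)=\dim H^{p,q}(V)^G+
\begin{cases}N&\text{if }0<p=q<n,\\0&\text{otherwise.}\end{cases}
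\label{hodge}
\end{align}
The second term contributes $N\sum_{p=1}^{n-1}(-y)^p$ to $\chi_y(X)$.

The first term is the average over $G$ of the traces on $H^{p,q}(V)$.
By the K\"unneth formula, the identity contributes
$|G|^{-1}(1-y)^n\prod_i(1-g_i)$. By the K\"unneth formula,
Theorem \ref{lefschetz} and $(*)$, the other elements contribute
\begin{align*}
\frac1{|G|}\sum_{P\in Z}\ \sum_{\zeta\in\mu_r\setminus\{1\}}
\Bigl(\frac{1+y\zeta}{1-\zeta}\Bigr)^n.
\end{align*}
Since $|Z|/|G|=N/r$, we obtain (\ref{eqRR}).
\end{proof}

\begin{prop}\label{values}
The invariants of our varieties are
\begin{center}
\begin{tabular}{c|ccc}
 & $\chi(\sO)$ & $\sigma$ & $e$ \\ \hline
$X_{4,5}$ & $-35$ & $165$ & $1825$ \\
$X_{4,4}$ & $-20$ & $-96$ & $736$ \\
$X_{3,4}$ & $-5$ & $0$ & $128$
\end{tabular}
\end{center}
and $\chi(\sO_{Y_m})=-16m-8$.
\end{prop}

\begin{proof}
For $\zeta=\exp(2\pi\sqrt{-1}\,k/r)$ with $0<k<r$, put $t_k=\cot(\pi k/r)$.
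Then
\begin{align*}
\frac{1+\zeta}{1-\zeta}=\sqrt{-1}\,t_k,\qquad
\frac1{1-\zeta}=\frac{1+\sqrt{-1}\,t_k}2.
\end{align*}
Put $s_l=\sum_{k=1}^{r-1}t_k^l$, which vanishes for odd $l$. We get
\begin{gather*}
c_{4,r}(0)=\frac{r-1-6s_2+s_4}{16r},\qquad c_{4,r}(1)=\frac{s_4}r-1,\\
c_{3,r}(0)=\frac{r-1-3s_2}{8r},\qquad c_{3,r}(1)=0,\qquad
c_{n,r}(-1)=n-\frac1r.
\end{gather*}
For $r=4$ the $t_k$ are $1,0,-1$, so $s_2=s_4=2$.
For $r=5$ the $t_k^2$ are $1\pm2/\sqrt5$, each taken twice, so $s_2=4$ and
$s_4=36/5$. The terms of (\ref{eqRR}) are therefore as follows.
\begin{center}
\begin{tabular}{c|ccccc}
 & $\prod_i(1-g_i)/|G|$ & $N$ & $c_{n,r}(0)$ & $c_{n,r}(1)$ & $c_{n,r}(-1)$
\\ \hline
$X_{4,5}$ & $25$ & $375$ & $-4/25$ & $11/25$ & $19/5$ \\
$X_{4,4}$ & $1$ & $192$ & $-7/64$ & $-1/2$ & $15/4$ \\
$X_{3,4}$ & $-1/2$ & $48$ & $-3/32$ & $0$ & $11/4$ \\
$Y_m$ & $12m-8$ & $256m$ & $-7/64$ & $-1/2$ & $15/4$
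\end{tabular}
\end{center}
It remains to put $y=0,1,-1$ in (\ref{eqRR}).
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{proofA}
Let $X=X_{4,5}$. By Propositions \ref{positive} and \ref{values}, $K_X$ is
ample and $\chi(\omega_X)=\chi(\sO_X)=-35$.
We first describe the holomorphic forms on $X$. This also confirms the value
$-35=1-84+48$ without the Lefschetz formula.

\begin{lem}\label{forms}
We have $(h^{1,0},h^{2,0},h^{3,0},h^{4,0})=(0,0,84,48)$.
Under $K_V=\sO_V(2,2,2,2)$, a basis of $H^0(X,K_X)=H^0(V,K_V)^G$ is given by
the monomials
\begin{align}
\frac{x_{uk}\,x_{vl}}{x_{uj}\,x_{vj}}\prod_{i=1}^4x_{ij}^2,\qquad
\{j,k,l\}=\{0,1,2\},\quad k<l,\quad 1\le u,v\le4. \label{monomials}
\end{align}
\end{lem}

\begin{proof}
The space $H^0(C,K_C)$ has a basis consisting of the residues of the forms
\begin{align*}
x_0^{a_0-1}x_1^{a_1-1}x_2^{a_2-1}\,
\frac{x_0\,dx_1\wedge dx_2+x_1\,dx_2\wedge dx_0+x_2\,dx_0\wedge dx_1}
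{x_0^5+x_1^5+x_2^5},
\end{align*}
where the $a_j$ are positive integers with sum $5$.
The element $(\zeta_0,\zeta_1,\zeta_2)$ of $G$ multiplies this form by
$\prod_j\zeta_j^{a_j}$. By (\ref{hodge}) we get
$h^{p,0}(X)=\binom4p\nu_p$. Here $\nu_p$ is the number of $p\times3$ matrices
of positive integers whose row sums are $5$ and whose column sums are
divisible by $5$.

For $p\ge1$ the sum $5p$ of all entries must be at least $15$, so
$\nu_1=\nu_2=0$. For $p=3,4$ we subtract $1$ from every entry.

If $p=3$, we obtain the non-negative integer matrices with all row and column
sums $2$. Each is a sum of two permutation matrices. This decomposition is
unique up to order, because the only linear relation among the six permutation
matrices equates the sum of the three even ones with the sum of the three odd
ones. Hence $\nu_3=\binom72=21$.

If $p=4$, we obtain the non-negative integer matrices with row sums $2$ and
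with column sums $6,1,1$ in some order.
They are the exponents of the monomials (\ref{monomials}), so
$\nu_4=3\cdot4\cdot4=48$.
\end{proof}

\begin{lem}\label{free}
The divisor $K_X$ is globally generated.
\end{lem}

\begin{proof}
Let $\eta\in H^0(X,K_X)$ correspond to $s\in H^0(V,K_V)^G$.
The proof of Lemma \ref{smooth} shows that $\pi^*\wdiv(\eta)=b^*\wdiv(s)-E$.
So it suffices to see that the monomials (\ref{monomials}) generate
$\sI_Z\otimes\sO_V(K_V)$.

Let $P\notin Z$. At most four of the twelve coordinates vanish at $P$.
Hence there is a $j$ such that $x_{ij}(P)=0$ for at most one $i$.
If there is such an $i$, we take $u=v=i$. Otherwise we take $u$ and $v$ with
$x_{uk}(P)\neq0$ and $x_{vl}(P)\neq0$, which exist because
$P\notin Z_k\cup Z_l$. In both cases (\ref{monomials}) does not vanish at $P$.

Let $P\in Z$. By symmetry we may assume that $P\in Z_1$.
For $(j,k,l)=(0,1,2)$ the monomial (\ref{monomials}) is $x_{u1}$ times a unit
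near $P$. As $u$ varies, these generate the maximal ideal of $P$.
\end{proof}

\begin{lem}\label{simply}
The variety $X$ is simply connected.
\end{lem}

\begin{proof}
The cover $C\to C/G=\mP^1$ has three branch points, each of order $5$.
So the lifts of the elements of $G$ to the universal cover $\mH$ of $C$ form
the triangle group
\begin{align*}
\Delta=\langle\delta_0,\delta_1,\delta_2\mid
\delta_0^5=\delta_1^5=\delta_2^5=\delta_0\delta_1\delta_2=1\rangle.
\end{align*}
Its abelianization is $(\mZ/5\mZ)^2$, so the kernel of $\Delta\to G$ is the
commutator subgroup $\Delta'$.

Let $\Gamma\subset\Delta^4$ consist of the quadruples whose entries have the
same image in $G$. Then $X=U/\Gamma$, where $U$ is the blow-up of $\mH^4$ along
the preimage of $Z$. The manifold $U$ is simply connected and $\Gamma$ acts
properly discontinuously. Hence M.\,A.\@ Armstrong's theorem (\cite{Ar68})
gives $\pi_1(X)=\Gamma/\Gamma_0$, where $\Gamma_0$ is the normal subgroup
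generated by the elements having a fixed point on $U$.

For every $h\in\Delta$, the element
$(h\delta_jh^{-1},\delta_j,\delta_j,\delta_j)$ of $\Gamma$ fixes a point of
$\mH^4$. By $(*)$ it fixes the exceptional divisor over this point pointwise,
so it lies in $\Gamma_0$.
Dividing by the element with $h=1$, we find that
$(h\delta_jh^{-1}\delta_j^{-1},1,1,1)\in\Gamma_0$.
The subgroup $\{h\mid(h,1,1,1)\in\Gamma_0\}$ is normal in $\Delta$, because
$\Gamma$ projects onto $\Delta$. Therefore it contains $\Delta'$.
By symmetry $(\Delta')^4\subset\Gamma_0$.
Since the elements $(\delta_j,\delta_j,\delta_j,\delta_j)$ generate
$\Gamma/(\Delta')^4=G$, we conclude that $\Gamma_0=\Gamma$.
\end{proof}

This proves the theorem for $n=4$.
For $n\ge5$, take the product $X'$ of $X$ and $n-4$ curves of genus $g\ge2$.
Its canonical bundle is ample and globally generated, and
$\chi(\omega_{X'})=-35(g-1)^{n-4}$.
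\qed

\subsection{Proof of Theorem \ref{thmB}}\label{proofB}
Let $W_n$ be the space of real polynomials $\sum_{p=0}^nc_py^p$ with
$c_p=(-1)^nc_{n-p}$. The $c_p$ with $p\le n/2$ are coordinates on $W_n$, so
$\lambda$ is a non-zero linear form on $W_n$ evaluated at $\chi_y(X)$.
A basis of $W_n$ is
\begin{align}
(1-y)^{n-2k}y^k\qquad(0\le k\le n/2). \label{basis}
\end{align}

\begin{proof}[Proof for $n=4$]
By (\ref{basis}), an element of $W_4$ is determined by its values at
$y=0,1,-1$. Let $B$ be a curve of genus $2$.
By Propositions \ref{positive} and \ref{values}, we have the following minimal
manifolds of general type.
\begin{center}
\begin{tabular}{l|ccc}
 & $\chi(\sO)$ & $\sigma$ & $e$ \\ \hline
$F_1=X_{4,5}$ & $-35$ & $165$ & $1825$ \\
$F_2=X_{4,4}$ & $-20$ & $-96$ & $736$ \\
$F_3=X_{3,4}\times B$ & $5$ & $0$ & $-256$ \\
$F_4=B^4$ & $1$ & $0$ & $16$
\end{tabular}
\end{center}
The last three rows are linearly independent, so the $\chi_y(F_i)$ span $W_4$.
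Moreover, each column shows that
\begin{align}
32\,\chi_y(F_1)+55\,\chi_y(F_2)+400\,\chi_y(F_3)+220\,\chi_y(F_4)=0.
\label{relation}
\end{align}
A non-zero linear form on $W_4$ does not vanish on all the $\chi_y(F_i)$.
Since the coefficients in (\ref{relation}) are positive, it is positive on one
of them and negative on another.

Finally, $\chi(\sO)$ is unbounded from above on products of four curves, and
it is unbounded from below on the $Y_m$ by Proposition \ref{values}.
\end{proof}

\begin{proof}[Proof for $n\ge5$]
Let $S$ be a smooth ample divisor on an abelian threefold.
Then $K_S$ is ample, $b_1(S)=6$ and $c_1^2(S)=c_2(S)>0$.
Hence $\sigma(S)=(c_1^2(S)-2c_2(S))/3\neq0$. We have
\begin{align*}
\chi_y(B)=-(1-y),\qquad \chi_y(S)=\chi(\sO_S)(1-y)^2+\sigma(S)\,y.
\end{align*}
By (\ref{basis}), the $\chi_y$-genera of the products
$T=B^{n-4-2k}\times S^k$ with $0\le k\le(n-4)/2$ span $W_{n-4}$.
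By (\ref{basis}) again, the products of elements of $W_4$ and $W_{n-4}$ span
$W_n$. So for one of these $T$, the linear form
$f\mapsto\lambda(f\cdot\chi_y(T))$ on $W_4$ is non-zero.
The case $n=4$ now gives indices $i$ and $i'$ with
\begin{align*}
\lambda(F_i\times T)>0>\lambda(F_{i'}\times T).
\end{align*}
Since $n\ge5$, we have $b_1(T)>0$, so $T$ has a connected \'etale cover $T_d$
of every degree $d$.
Both $F_i\times T_d$ and $F_{i'}\times T_d$ are minimal manifolds of general
type, and their values of $\lambda$ are $d$ times the two numbers above.
\end{proof}

\end{document}
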